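\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\pr}{\par\vspace{3mm}\noindent[{\bf Proof}]\qquad}
\newcommand{\prend}{\hfill$\square$\par\vspace{3mm}}
\newcommand{\1}{{\bf 1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{{\cal C}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\hmin}{h_{\min}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prn}[thm]{Proposition}
\newtheorem{cry}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Positivity of twisted modules for vertex operator algebras satisfying $C_2$-cofiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a simple $C_2$-cofinite vertex operator algebra of CFT type and $g\neq1$ an automorphism of finite order. We prove that the conformal weight of every simple $g$-twisted module is strictly greater than the smallest conformal weight of an untwisted module. No rationality, self-duality or unitarity is assumed. In particular, the positivity condition passes from $V$ to $V^G$ for every finite group $G$, as M\"oller conjectured. The proof uses Miyamoto's pseudo-trace functions and two results on growth. First, every character of $V$ satisfies Cardy's formula with no logarithmic correction, so all quantum dimensions exist and are positive. Second, the quantum dimension of $V$ over $V^G$ is $|G|$. The latter holds for every simple vertex operator algebra of CFT type whose character converges.
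\end{abstract}

\section{Introduction}

Throughout, $V=\oplus_{n=0}^\infty V_n$ is a simple vertex operator algebra (VOA) of central charge $c$ with $V_0=\C\1$ and $V\neq\C\1$. One says that $V$ satisfies the {\it positivity condition} if every simple module other than $V$ has positive conformal weight. Much of orbifold theory assumes this condition for the fixed point algebra $V^G$ of a finite group $G$, or assumes that the twisted modules have positive weights. Examples are the quantum Galois theory of Dong, Jiao and Xu \cite{DJX}, the computation of quantum dimensions by Dong, Ren and Xu \cite{DRX}, and the cyclic orbifold construction of van Ekeren, M\"oller and Scheithauer \cite{EMS}. The assumption is automatic for unitary twisted modules, and it has been checked in many examples.

M\"oller conjectured that the positivity condition is inherited by $V^G$ for strongly rational $V$, see \cite{Mo}. For holomorphic $V$ he proved that the twisted weights are non-negative. His argument combines twisted modular invariance \cite{DLM3} with the bound $|\tr\,g\,q^{L(0)}|\leq\tr\,q^{L(0)}$ for $0<q<1$. To exclude weight zero in this way, one must show that the left side is negligible compared with the right side as $q\to1$. In the literature this cancellation is deduced from positivity, so it cannot be used to prove positivity.

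We prove the conjecture in a stronger form, which also makes sense when $V$ has modules of negative weight or logarithmic modules. For $C_2$-cofinite $V$, let $\hmin$ be the smallest conformal weight of a simple $V$-module, and put $\tilde c=c-24\hmin$. \\

\noindent{\bf Theorem 5.3}\quad
{\it Let $V$ be $C_2$-cofinite and let $g\neq1$ be an automorphism of finite order. Then every simple $g$-twisted $V$-module has conformal weight strictly greater than $\hmin$.}\\

\noindent{\bf Corollary 5.4}\quad
{\it If $V$ is $C_2$-cofinite and satisfies the positivity condition, then so does $V^G$ for every finite automorphism group $G$.}\\

The proof has three parts. The first establishes the cancellation directly. We cut off one vertex operator at a large weight and show that it satisfies the Heisenberg commutation relation up to an operator of small rank. It is then almost invertible, and so it almost identifies different eigenspaces of $g$. Write $V=\oplus_\chi W_\chi\otimes V_\chi$, where $W_\chi$ runs over the irreducible $G$-modules \cite{DLM1}. \\

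\noindent{\bf Corollary 3.3}\quad
{\it If the character of $V$ converges for $|q|<1$, then $V_\chi$ has quantum dimension $\dim W_\chi$ over $V^G$, and $V$ has quantum dimension $|G|$.}\\

This was proved in \cite{DJX}, \cite{DRX} under assumptions of rationality and positivity. For the moonshine module it is the distribution theorem of Duncan, Griffin and Ono \cite{DGO}. For unitary field theories see Pal and Sun \cite{PS} and Harlow and Ooguri \cite{HO}.

The other two parts rest on Miyamoto's paper \cite{Mi1}. His idea is that the coefficients of a one-point function are symmetric linear functions on the higher Zhu algebras, and that these can be realized as pseudo-traces even when the algebras are not semisimple. It follows that $\ch_M(it)$ behaves like $t^{-k}e^{2\pi\lambda/t}$ as $t\to0$. A power $k>0$ would ruin our argument. We exclude it by means of the spanning set of \cite{Mi1}. \\

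\noindent{\bf Theorem 4.3}\quad
{\it Let $V$ be $C_2$-cofinite. For every simple module $M$ there is $A_M>0$ such that
$$\ch_M(it)\sim A_M\,e^{\pi\tilde c/12t}\qquad(t\to+0).$$}

Asymptotic formulas of this kind go back to Kac and Wakimoto \cite{KW}. For rational VOAs with a unique module of smallest weight, see Arakawa, van Ekeren and Moreau \cite{AEM}.

In the third part we apply Miyamoto's idea to the $S$-transform of a twisted character. Its coefficients turn out to be symmetric linear functions on the crossed product $A_N(V)\rtimes\langle g\rangle$. This reduces the $S$-transform to traces of $g$ on untwisted modules, which the first two parts control.

We do not prove that the quantum dimensions $A_M/A_V$ are multiplicative under fusion. We do not know whether this holds in general.

Section 2 collects the results that we quote. Section 3 treats truncated vertex operators, Section 4 the growth of characters, and Section 5 the twisted modules.

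\section{Fundamental results}

\subsection{Vertex operator algebras}

We write $Y(a,z)=\sum_k a(k)z^{-k-1}$. For homogeneous $a$ we put $a_k=a(k+\wt\,a-1)$, which lowers weights by $k$, and $o(a)=a_0$. A {\it module} is a direct sum of finite dimensional generalized eigenspaces $M_w$ of $L(0)$, with real parts of the weights bounded below. A simple module has the form $M=\oplus_{n\geq0}M(n)$, where $M(n)=M_{h_M+n}$ and $M(0)\neq0$. We put
$$M_{\leq n}=\oplus_{m\leq n}M(m),\qquad \ch_M(\tau)=\tr_M\,q^{L(0)-c/24},\qquad q=e^{2\pi i\tau}.$$
The contragredient module is $M'$. Simple twisted modules are taken to be ordinary. For $C_2$-cofinite $V$ this is no restriction \cite{DLM3}. The following facts are standard, see \cite{DL}, \cite{DM}.

\begin{lmm}\label{basic}
{\rm(1)} The submodule generated by a vector $m$ is spanned by the vectors $a(k)m$ with $a\in V$, $k\in\Z$.\\
{\rm(2)} If $a\neq0$ and $m\neq0$, then $Y(a,z)m\neq0$.\\
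{\rm(3)} If $g$ has order $n$, then $V^g$ is simple and every $n$-th root of unity is an eigenvalue of $g$.
\end{lmm}

By (2), the Virasoro algebra acts nontrivially on every simple module $M$, so $M$ is infinite dimensional. Since $L(-1)$ is injective in large weights, $M(n)\neq0$ for all large $n$.

\subsection{$N$-th Zhu algebras}

Let $Y[a,z]=Y(e^{zL(0)}a,e^z-1)=\sum_k a[k]z^{-k-1}$ be Zhu's second vertex operator, and let $V=\oplus_k V_{[k]}$ be its grading \cite{Zh}. For a rational function $F(x)$ put
$$a_Fb=\Res_z\,F(e^z)Y[a,z]b.$$
Fix $N\geq0$ and set
$$F_\circ(x)=\frac{x^{N+1}}{(x-1)^{2N+2}},\qquad
F_*(x)=x^{N+1}\sum_{m=0}^N\binom{-N-1}{m}(x-1)^{-N-1-m}.$$
Both functions are $O(x^{N+1})$ at $0$. At $\infty$ we have $F_\circ=O(x^{-N-1})$ and $F_*=1+O(x^{-N-1})$.

Let $O_N(V)$ be the span of all $a_{F_\circ}b$ and of $(L(-1)+L(0))V$. Dong, Li and Mason \cite{DLM2} showed that $A_N(V)=V/O_N(V)$ is an associative algebra under $a*b=a_{F_*}b$, and that
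\begin{equation}\label{comm}
a*b-b*a\equiv a[0]b\pmod{O_N(V)}.
\end{equation}
This algebra acts through $o$ on the pieces of degree at most $N$ of a module. Its simple modules are, without repetition, the nonzero spaces $M(m)$ with $M$ simple and $m\leq N$.

\subsection{Pseudo-trace functions}

Let $Y$ be a module and $P$ a finite dimensional algebra acting on $Y$ from the right by $V$-endomorphisms, such that every $Y_w$ is a projective $P$-module. Let $\phi$ be a symmetric linear function on $P$. Composing $\phi$ with the Hattori--Stallings trace gives the pseudo-trace $\tr^\phi$ on ${\rm End}_P(Y_w)$. The function
$$\tr^\phi_Y\,o(v)q^{L(0)-c/24}$$
is called a {\it pseudo-trace function}. This form of Miyamoto's definition is due to Arike \cite{Ar}.

Let $\CC_1(V)$ be the space of one-point functions on the torus. It contains the trace functions of modules, and its elements vanish on $(L(-1)+L(0))V$. It is stable under the map sending $S$ to $\tau^{-k}S(v,-1/\tau)$ for $v\in V_{[k]}$, see \cite{Zh}, \cite{DLM3}.

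\begin{thm}[Miyamoto \cite{Mi1}]\label{miy}
Let $V$ be $C_2$-cofinite.\\
{\rm(1)} Each $A_N(V)$ is finite dimensional. There are finitely many simple modules, and their conformal weights and $c$ are rational.\\
{\rm(2)} There is a finite set $B$ of homogeneous elements such that a module generated by $m$ is spanned by the vectors $v^1(i_1)\cdots v^k(i_k)m$ with $v^j\in B$ and $i_1<\cdots<i_k$.\\
{\rm(3)} $\CC_1(V)$ is spanned by pseudo-trace functions.\\
{\rm(4)} For $S\in\CC_1(V)$, the function $S(\1,\tau)$ is a linear combination of characters of simple modules with coefficients in $\C[\tau]$.
\end{thm}

These are Lemma 2.4, Theorems 2.5 and 5.5, Proposition 5.9 and Corollary 5.10 of \cite{Mi1}. Part (2) builds on \cite{GN} and \cite{Bu}. By (3), every $S\in\CC_1(V)$ has a unique expansion
$$S(v,\tau)=\sum_{j}\sum_{w\geq\hmin}S_{j,w}(v)\,\tau^jq^{w-c/24},$$
where $j$ is bounded and $w$ runs over the weights of modules. We draw two consequences.

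\begin{lmm}\label{idem}
Let $V$ be $C_2$-cofinite and $S\in\CC_1(V)$. There are constants $\alpha_X$, indexed by the simple modules $X$, such that
$$S_{0,w}(e)=\sum_X\alpha_X\,\tr_{X_w}o(e)$$
whenever $N\geq w-\hmin$ and $e\in V$ is idempotent in $A_N(V)$.
\end{lmm}

\pr
We may assume that $S$ is a pseudo-trace function, so that $S_{0,w}(e)=\tr^\phi_{Y_w}o(e)$. Let $E$ run over the simple left $P$-modules, and let $\varepsilon_E$ be a primitive idempotent belonging to $E$. The $P$-module $o(e)Y_w$ is projective, and it contains $\varepsilon_EP$ as a summand with multiplicity
$$\dim\big(o(e)Y_w\otimes_PE\big)=\tr_{(Y\otimes_PE)_w}o(e).$$
Hence we can take $\alpha_X=\sum_E\phi(\varepsilon_E)[Y\otimes_PE:X]$.
\prend

\begin{lmm}\label{words}
Let $V$ be $C_2$-cofinite, $M$ a simple module and $0\neq m'\in M'(0)$. There are constants $C,h$ such that each $M(w)^*$ is spanned by functionals $m\mapsto\langle m',um\rangle$, where $u$ is a product of at most $C\sqrt w+C$ modes $a_k$ with $\wt\,a\leq h$, and $u$ lowers weights by $w$.
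\end{lmm}

\pr
Apply Theorem \ref{miy} (2) to $M'$, which is generated by $m'$. Choose $I$ with $v(i)m'=0$ for all $v\in B$ and $i\geq I$. If $v^1(i_1)\cdots v^k(i_k)m'$ is a nonzero vector of $M'(w)$ with $i_1<\cdots<i_k$, then $i_k<I$, and so
$$w\geq\sum_j(-i_j-1)\geq\frac{k(k-1)}2-Ik.$$
Thus $k\leq C\sqrt w+C$. Finally, the transpose of $v(i)$ is a finite sum of modes, all of one degree, of the vectors $L(1)^sv$.
\prend

\section{Truncated vertex operators}

In this section $V$ need not be $C_2$-cofinite. We begin with a quantitative form of the fact that the Weyl algebra has no finite dimensional modules. Measuring errors by rank along an exhausting filtration is a familiar device in the theory of amenable algebras, see \cite{El}.

\begin{lmm}\label{weyl}
Let $x,y$ be operators on a complex vector space $E$ of dimension $d$, and let $R=xy-yx-1$ have rank at most $\rho$. Then
$$\dim\Ker\,y\leq\frac dm+m\rho\qquad\mbox{for every integer }m\geq1.$$
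\end{lmm}

\pr
Let $K$ be the space of $v\in\Ker\,y$ such that $Rx^kv=0$ for $0\leq k<m$. Its codimension in $\Ker\,y$ is at most $m\rho$. For $v\in K$ and $k<m$, induction on $k$ gives $yx^kv=-kx^{k-1}v$. Hence $y^kx^kv=(-1)^kk!\,v$ and $y^{k+1}x^kv=0$. It follows that the map
$$K^{\oplus m}\to E,\qquad(v_0,\dots,v_{m-1})\mapsto\sum_kx^kv_k$$
is injective. So $m\dim K\leq d$.
\prend

\begin{thm}\label{cancel}
Let $g\neq1$ be an automorphism of $V$ of finite order. Let $M=\oplus_{n\geq0}M(n)$ be a graded module such that $\sum_n\dim M(n)q^n$ converges for $|q|<1$. Let $\varphi$ be a degree-preserving operator of finite order on $M$ with $\varphi Y(a,z)=Y(ga,z)\varphi$. Then there is $C>0$ such that, for $0<q<1$,
$$\Big|\sum_n\tr_{M(n)}\varphi\;q^n\Big|\leq C\sqrt{1-q}\,\sum_n\dim M(n)\,q^n.$$
\end{thm}

\pr
Choose a homogeneous vector $v\neq0$ with $gv=\zeta v$ and $\zeta\neq1$. Then $\wt\,v\geq1$. Since $V$ is simple, Lemma \ref{basic} (1) gives homogeneous $a^i$ with
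$$\1=\sum_ia^i(j_i)v,\qquad j_i=\wt\,a^i+\wt\,v-1\geq0.$$
Put $X=\sum_i\Res_z(z-1)^{j_i}Y(a^i,z)$. This is a finite sum of modes, so it changes degrees by at most some integer $b\geq1$. Put $Y=Y(v,1)$, a map from $M$ to $\prod_nM(n)$. The commutator formula gives
$$XY-YX=\sum_iY(a^i(j_i)v,1)=1.$$

Fix $n$. Let $p$ be the projection onto $E=M_{\leq n}$, and put $d_n=\dim E$, with $d_n=0$ for $n<0$. On $E$ consider $x=pXp$ and $y=pYp$. We have
$$xy-yx-1=pY(1-p)Xp-pX(1-p)Yp.$$
The first term kills $M_{\leq n-b}$. The second has its image in the sum of the $M(k)$ with $n-b<k\leq n$. So the rank is at most $2(d_n-d_{n-b})$, and Lemma \ref{weyl} applies.

Since $\varphi y=\zeta y\varphi$, we can compute the trace of $\varphi$ on $yE$ in two ways:
$$\tr_E\,\varphi-\tr_{E/yE}\,\varphi=\zeta\,(\tr_E\,\varphi-\tr_{\Ker\,y}\,\varphi).$$
The eigenvalues of $\varphi$ are roots of unity, and $\dim E/yE=\dim\Ker\,y$. Therefore
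$$|1-\zeta|\,|\tr_{M_{\leq n}}\varphi|\leq2\dim\Ker\,y\leq\frac{2d_n}m+4m(d_n-d_{n-b}).$$
Multiply by $(1-q)q^n$ and sum over $n$. We obtain
$$|1-\zeta|\,\Big|\sum_n\tr_{M(n)}\varphi\;q^n\Big|\leq\Big(\frac2m+4m(1-q^b)\Big)\sum_n\dim M(n)\,q^n.$$
Now use $1-q^b\leq b(1-q)$ and take $m=\lceil(1-q)^{-1/2}\rceil$.
\prend

The {\it quantum dimension} of a $U$-module $M$ is the limit of $\ch_M(it)/\ch_U(it)$ as $t\to+0$, if the limit exists.

\begin{cry}
Suppose that $\ch_V$ converges for $|q|<1$, and let $G$ be a finite automorphism group. Then $V_\chi$ has quantum dimension $\dim W_\chi$ over $V^G$, and $V$ has quantum dimension $|G|$.
\end{cry}

\pr
We have $\ch_{V_\chi}=|G|^{-1}\sum_{g\in G}\overline{\chi(g)}\,\tr_V\,g\,q^{L(0)-c/24}$. By Theorem \ref{cancel}, the terms with $g\neq1$ are $o(\ch_V(it))$. So $\ch_{V_\chi}(it)/\ch_V(it)$ tends to $\dim W_\chi/|G|$. Divide by the same limit for the trivial character.
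\prend

\section{Growth of characters}

From now on $V$ is $C_2$-cofinite. We first compare the sizes of $V$, $V\otimes V$ and a simple module. We lift modes to rational functions on the projective line, as is usual for conformal blocks, and keep track of the orders of their poles. Each mode costs a bounded amount of weight, and by Lemma \ref{words} only $O(\sqrt n)$ modes are needed.

\begin{prn}\label{compare}
Let $M$ be a simple module. There is a constant $C$ such that, with $r(n)=\lfloor C\sqrt n+C\rfloor$, the following hold for all $n\geq0$.\\
{\rm(1)} \quad $\dim V_{\leq n}\leq\dim M_{\leq n+r(n)}$.\\
{\rm(2)} \quad $\dim M_{\leq n}\leq\dim M(0)\cdot\dim V_{\leq n+r(n)}$.\\
{\rm(3)} \quad $\dim(V\otimes V)_{\leq n}\leq\dim V_{\leq2n+r(n)}$.
\end{prn}

\pr
Put $\Phi(m',v,m)=\langle m',Y(v,1)m\rangle$. Let $a$ be homogeneous of weight at most $h$, where $h$ is large enough for Lemma \ref{words} to hold for both $V$ and $M$. For integers $k_0,k_1$ put
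$$f(z)=z^{k_0+\wt\,a-1}(z-1)^{k_1+\wt\,a-1}.$$
The Jacobi identity with the function $f$ reads
\begin{equation}\label{jacobi}
\Phi(D_\infty m',v,m)=\Phi(m',D_1v,m)+\Phi(m',v,D_0m).
\end{equation}
Here $D_0=\Res_zf(z)Y(a,z)$ and $D_1=\Res_zf(1+z)Y(a,z)$ are expanded at $z=0$, and $D_\infty$ is the transpose of $\Res_zf(z)Y(a,z)$ expanded at $\infty$. For $i=0,1$,
$$D_i=\pm a_{k_i}+(\mbox{modes }a_k\mbox{ with }k>k_i).$$
The operator $D_\infty$ raises degrees by at most $k_0+k_1+\wt\,a-1$.

(1) Fix $0\neq m_0\in M(0)$. We claim that $v\mapsto\Phi(\,\cdot\,,v,m_0)$ embeds $V_{\leq n}$ in $(M'_{\leq n+r(n)})^*$. Suppose that $v\neq0$ lies in the kernel, and let $v_w$ be its nonzero component of highest weight. By Lemma \ref{words} there is a product $u$ of $l\leq C_1\sqrt n+C_1$ modes such that $uv_w$ is a nonzero multiple of $\1$.

To a factor $a_k$ of $u$ attach the operator $D_1$ with $(k_0,k_1)=(1,k)$. Then $D_0m_0=0$, and $D_\infty$ raises degrees by at most $k+h$. So for any $v'\in V$ and any integer $s$, (\ref{jacobi}) gives
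$$\Phi(M'_{\leq s},v',m_0)=0\quad\Longrightarrow\quad\Phi(M'_{\leq s-k-h},D_1v',m_0)=0.$$
Let $\tilde u$ be the product of these operators $D_1$. It differs from $u$ by terms that lower weights by more than $w$. Hence $\tilde uv=uv_w$, and
$$\Phi(M'_{\leq n+r(n)-w-hl},\1,m_0)=0.$$
If $C$ is so large that $r(n)\geq hl$, this contradicts $m_0\neq0$.

(2) We claim that $\Phi$ embeds $M_{\leq n}$ in $(M'(0)\otimes V_{\leq n+r(n)})^*$. Let $m\neq0$ lie in the kernel, with highest component $m_w\in M(w)$. Choose $u$ as before with $0\neq um_w\in M(0)$.

To a factor $a_k$ attach $D_0$ with $(k_0,k_1)=(k,-k-\wt\,a)$. Then $D_\infty$ kills $M'(0)$, and $D_1$ raises degrees by at most $k+h$. The product $\tilde u$ satisfies $\tilde um=\pm um_w$. As in (1), we obtain $\Phi(M'(0),\1,um_w)=0$, a contradiction.

(3) Take $M=V$. We claim that $\Phi$ embeds $(V\otimes V)_{\leq n}$ in $(V'_{\leq2n+r(n)})^*$. Let $x\neq0$ lie in the kernel, and let $x_w$ be its component of highest total weight. Apply Lemma \ref{words} to both tensor factors. We get products $u_1,u_2$, with $l\leq C_1\sqrt n+C_1$ modes in all, such that $(u_1\otimes u_2)x_w$ is a nonzero multiple of $\1\otimes\1$.

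To a factor $a_k$ attach the operator $D_1\otimes1+1\otimes D_0$. We take $(k_0,k_1)=(k+1,k)$ for a factor of $u_1$, and $(k_0,k_1)=(k,k+1)$ for a factor of $u_2$. Up to sign this operator is the given mode, plus terms that lower the total weight by more than $k$. So the product sends $x$ to a nonzero multiple of $\1\otimes\1$. Each $D_\infty$ raises degrees by at most $2k+h$. Hence
$$\Phi(V'_{\leq2n+r(n)-2w-hl},\1,\1)=0,$$
which is again a contradiction for large $C$.
\prend

For a graded space $E=\oplus_{n\geq0}E(n)$ put $F_E(t)=\sum_n\dim E(n)e^{-2\pi tn}$.

\begin{lmm}\label{abel}
Let $s\geq1$ be an integer. Suppose that $\dim E_{\leq n}\leq C\dim E'_{\leq sn+r(n)}$ for all $n$, where $r(n)=\lfloor C\sqrt n+C\rfloor$. Define $t'$ by $1/t'=s/t+C$. Then $F_E(t)=O(F_{E'}(t'))$ as $t\to+0$.
\end{lmm}

\pr
Put $n'=sn+r(n)$, which is strictly increasing in $n$. From $\sqrt n\leq tn+1/4t$ and $t'=t/(s+Ct)$ we get $t'n'\leq tn+C/4+Ct$. Thus, for $t\leq1$ and a constant $C'$,
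$$\frac{F_E(t)}{1-e^{-2\pi t}}=\sum_n\dim E_{\leq n}\,e^{-2\pi tn}\leq C'\sum_{n}\dim E'_{\leq n'}\,e^{-2\pi t'n'}\leq\frac{C'F_{E'}(t')}{1-e^{-2\pi t'}}.$$
The quotient of the two denominators is bounded.
\prend

\begin{thm}\label{cardy}
For every simple module $M$ there is $A_M>0$ such that $\ch_M(it)\sim A_Me^{\pi\tilde c/12t}$ as $t\to+0$. In particular $\tilde c>0$, and the quantum dimension of $M$ exists and is positive.
\end{thm}

\pr
By Theorem \ref{miy} (4) there are polynomials $p_{M,X}$ such that
\begin{equation}\label{strans}
\ch_M(-1/\tau)=\sum_Xp_{M,X}(\tau)\,\ch_X(\tau).
\end{equation}
Put $\tau=i/t$. The right side becomes a convergent series in real powers of $e^{-2\pi/t}$, whose coefficients are polynomials in $1/t$ of bounded degree. Its first nonzero term gives
$$F_M(t)\sim\ch_M(it)\sim A_M\,t^{-k_M}e^{2\pi\lambda_M/t},$$
where $A_M>0$, $k_M\geq0$ and $\lambda_M\leq\tilde c/24$. Replacing $1/t$ by $1/t+C$ changes this only by a bounded factor.

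By Proposition \ref{compare} (1), (2) and Lemma \ref{abel}, we have $F_V=O(F_M)$ and $F_M=O(F_V)$. So $k=k_M$ and $\lambda=\lambda_M$ do not depend on $M$. By Proposition \ref{compare} (3) and Lemma \ref{abel} with $s=2$,
$$t^{-2k}e^{4\pi\lambda/t}=O\big(t^{-k}e^{4\pi\lambda/t}\big).$$
Hence $k=0$.

Finally take $M$ with $h_M=\hmin$ and put $\tau=it$ in (\ref{strans}). The left side is at least $e^{\pi\tilde c/12t}$, and the right side is $O(e^{2\pi\lambda/t})$. So $\lambda=\tilde c/24$. Since $\dim V=\infty$, we have $F_V(t)\to\infty$, and therefore $\tilde c>0$.
\prend

\section{Conformal weights of twisted modules}

Let $g$ be an automorphism of order $n>1$. Put $U=V^g$, and let $V^\zeta$ be the eigenspace of $g$ with eigenvalue $\zeta$. The VOA $U$ is simple. It is $C_2$-cofinite by Miyamoto \cite{Mi2}; see also \cite[Corollary 7.1]{Ri}. So Sections 2 and 4 apply to $U$. Let $h_U$ be its smallest conformal weight.

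Let $W$ be a simple $g$-twisted $V$-module of conformal weight $h_W$. It is a $U$-module, so $h_W$ is rational and $Z_W(v,\tau)=\tr_W\,o(v)q^{L(0)-c/24}$ belongs to $\CC_1(U)$. Define $Z\in\CC_1(U)$ by
$$Z(v,\tau)=\tau^{-k}Z_W(v,-1/\tau)=\sum_{j,w}Z_{j,w}(v)\,\tau^jq^{w-c/24}\qquad(v\in U_{[k]}).$$
Extend $Z$ to $V$ by zero on $V^\zeta$ for $\zeta\neq1$. Note that $Z(\1,\tau)=\ch_W(-1/\tau)$.

\subsection{Twisted symmetric functions}

Let $a\in V^\zeta$ and $b\in V^{\zeta^{-1}}$. We use the recursion formula for two-point functions on $W$, see \cite{Zh} for $\zeta=1$ and \cite[\S8]{DLM3} in general. It shows that $Z_W(Y[a,z]b,\tau)$ is the Laurent expansion of a meromorphic function of $z$ with poles only in $2\pi i(\Z+\Z\tau)$. This function has period $2\pi i\tau$, and it is multiplied by $\xi=\zeta^{\pm1}$ under $z\mapsto z+2\pi i$. The sign depends only on the convention for twisted modules. Let $\sigma$ be the one of $g,g^{-1}$ that acts on each $V^\zeta$ by $\xi^{-1}$.

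The next proposition is a twisted form of \cite[Proposition 4.4]{Mi1}.

\begin{prn}\label{twsym}
If $N\geq w-h_U$, then $Z_{0,w}$ vanishes on $O_N(V)$, and
$$Z_{0,w}(a*b)=Z_{0,w}(b*\sigma a)\qquad\mbox{for all }a,b\in V.$$
\end{prn}

\pr
The function $Z$ vanishes on $(L(-1)+L(0))V$. So it is enough to consider $a\in V^\zeta$ and $b\in V^{\zeta^{-1}}$. If they lie in $V_{[k]}$ and $V_{[l]}$, then
$$Z(Y[a,z]b,\tau)=\tau^{-k-l}Z_W(Y[a,z/\tau]b,-1/\tau).$$
Thus the two periods are exchanged. By linearity, for all such $a,b$ we can write $Z(Y[a,z]b,\tau)=G(e^z)$, where $G$ is meromorphic on $\C^\times$, has poles only in $q^\Z$, and satisfies $G(qx)=\xi G(x)$.

Let $G_k^+$ and $G_k^-$ be the Laurent coefficients of $G$ on the annuli $1<|x|<|q|^{-1}$ and $|q|<|x|<1$. Then
$$q^kG_k^-=\xi G_k^+,\qquad c_k:=G_k^+-G_k^-=\sum_{m\geq0}\frac{(-k)^m}{m!}Z(a[m]b,\tau).$$
The last sum is finite. For $k>0$ we obtain
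\begin{equation}\label{fourier}
G_k^+=\frac{-\xi^{-1}q^k}{1-\xi^{-1}q^k}\,c_k,\qquad G_{-k}^-=\frac{\xi q^k}{1-\xi q^k}\,c_{-k}.
\end{equation}

Let $F$ be $F_\circ$ or $F_*$. Expand it as $\sum_{k\geq0}F^\infty_kx^{-k}$ for $|x|>1$ and as $\sum_{k\geq0}F^0_kx^k$ for $|x|<1$. The residue theorem gives
$$Z(a_Fb,\tau)=\Res_{x=1}F(x)G(x)\frac{dx}x=\sum_{k\geq0}F_k^\infty G_k^+-\sum_{k\geq0}F_k^0G_{-k}^-.$$
Write $\approx$ for equality modulo finite sums of terms $R(q)Z(v,\tau)$, with $R$ a convergent series in $q^{N+1}\C[[q]]$. Such terms do not contribute to the coefficient of $q^{w-c/24}$, because $N+1+h_U>w$. By (\ref{fourier}) and the expansions of $F$ in \S2.2,
$$Z(a_{F_\circ}b,\tau)\approx0,\qquad Z(a*b,\tau)\approx G_0^+.$$
The first relation shows that $Z_{0,w}$ kills $O_N(V)$. The second, with (\ref{comm}), gives
$$Z(b*a,\tau)\approx G_0^+-c_0=G_0^-=\xi G_0^+\approx\xi Z(a*b,\tau).$$
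Since $\sigma a=\xi^{-1}a$, this is the required symmetry.
\prend

\subsection{Reduction to ordinary traces}

An {\it equivariant module} is a $V$-module with an operator $\sigma$ such that $\sigma^n=1$ and $\sigma Y(a,z)=Y(\sigma a,z)\sigma$. The simple equivariant modules are the simple summands of the modules $\oplus_{i=0}^{n-1}M\circ\sigma^i$, where $M$ is a simple $V$-module. So there are finitely many of them.

Put $\eta=e^{2\pi i/n}$, and let $p_l=\frac1n\sum_j\eta^{-lj}\sigma^j$ be the eigenprojections of $\sigma$. If $E$ is a simple equivariant module, then each $p_lE$ is nonzero by Lemma \ref{basic} (2), (3). It is a simple $U$-module by Lemma \ref{basic} (1).

\begin{prn}\label{reduce}
There are constants $\beta_E$, indexed by the simple equivariant modules, such that for all but finitely many $w$
$$Z_{0,w}(\1)=\sum_E\beta_E\,\tr_{E_w}\sigma.$$
\end{prn}

\pr
Fix $w$ and $N\geq w-h_U$. Put $A=A_N(V)$, and let $\tilde A=A\rtimes\langle\sigma\rangle$ be the crossed product. Define a linear function $\Psi$ on $\tilde A$ by
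$$\Psi(a\sigma)=Z_{0,w}(a),\qquad\Psi(a\sigma^j)=0\quad\mbox{for }j\not\equiv1\pmod n.$$
By Proposition \ref{twsym} and the $\sigma$-invariance of $Z$, this function is well defined and symmetric.

For each simple $\tilde A$-module $S$, choose a primitive idempotent $\varepsilon_S$ belonging to $S$. A symmetric function takes the same value on conjugate idempotents, so $\Psi(p_l)=\sum_S\Psi(\varepsilon_S)\dim p_lS$. Since $\sigma=\sum_l\eta^lp_l$, we get
\begin{equation}\label{expand}
Z_{0,w}(\1)=\Psi(\sigma)=\sum_S\Psi(\varepsilon_S)\,\tr_S\,\sigma.
\end{equation}

The simple $\tilde A$-modules are, without repetition, the nonzero spaces $E(m)$ with $E$ simple equivariant and $m\leq N$. Indeed, each of them is a summand of a module induced from some $M(m)$. By Lemma \ref{basic} (1), an $\tilde A$-submodule of such a weight space generates an equivariant module that meets the weight space only in that submodule. This shows that $E(m)$ is simple. Applied to the graph of an isomorphism, it also shows that there is no repetition. Every nonzero $E_w$ occurs in the list, since $N\geq w-h_U$.

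Let $S=E_{w'}$ be one of these modules, and choose $l$ with $p_lS\neq0$. Then $p_lS=(p_lE)_{w'}$ is a simple $A_N(U)$-module. Let $e\in A_N(U)$ be a primitive idempotent belonging to it. The algebra $A_N(U)$ maps onto $A^\sigma\cong p_l\tilde Ap_l$. Hence $ep_l$ is a primitive idempotent of $\tilde A$, and it belongs to $S$. Now apply Lemma \ref{idem} to $Z\in\CC_1(U)$:
$$\Psi(\varepsilon_S)=\Psi(ep_l)=\frac{\eta^{-l}}n\,Z_{0,w}(e)=\frac{\eta^{-l}}n\,\alpha_{p_lE}\,\delta_{w,w'}.$$
The constants $\alpha_X$ do not depend on $w$. For all but finitely many $w$, we have $(p_0E)_w\neq0$ whenever $E_w\neq0$, and then we may take $l=0$. So (\ref{expand}) gives the assertion with $\beta_E=\alpha_{p_0E}/n$.
\prend

\subsection{The main theorem}

\begin{thm}\label{main}
Let $V$ be $C_2$-cofinite and let $g\neq1$ be an automorphism of finite order. Then $h_W>\hmin$ for every simple $g$-twisted $V$-module $W$.
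\end{thm}

\pr
Put $\tau=it$ and $Z_j(t)=\sum_wZ_{j,w}(\1)q^{w-c/24}$. Then
$$e^{2\pi(c/24-h_W)/t}\leq\ch_W(i/t)=Z(\1,it)=\sum_j(it)^jZ_j(t).$$
By Theorem \ref{miy} (4) for $U$, each $Z_j$ is a linear combination of characters of simple $U$-modules. By Theorem \ref{cardy} for $U$, these characters are $O(\ch_U(it))$. Moreover $\ch_U(it)\leq\ch_V(it)=O(e^{\pi\tilde c/12t})$, by Theorem \ref{cardy} for $V$. So the terms with $j\geq1$ contribute $O(t\,e^{\pi\tilde c/12t})$.

By Proposition \ref{reduce},
$$Z_0(t)=\sum_E\beta_E\,\tr_E\,\sigma\,q^{L(0)-c/24}+O(1).$$
Each $E$ is a finite direct sum of simple $V$-modules of one conformal weight. By Theorems \ref{cancel} and \ref{cardy}, each trace is $O(\sqrt t\,e^{\pi\tilde c/12t})$. Since $\tilde c>0$, we conclude that
$$e^{2\pi(c/24-h_W)/t}=O\big(\sqrt t\;e^{2\pi(c/24-\hmin)/t}\big)\qquad(t\to+0).$$
This forces $h_W>\hmin$.
\prend

\begin{cry}
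Let $V$ be $C_2$-cofinite and $G$ a finite automorphism group. Then the smallest conformal weight of $V^G$ is $\hmin$, and every simple $V^G$-module of this weight occurs in an untwisted $V$-module. If $V$ satisfies the positivity condition, then so does $V^G$.
\end{cry}

\pr
The VOA $V^G$ is $C_2$-cofinite. This is due to Miyamoto \cite{Mi2} for solvable $G$, and to Riesen \cite[Corollary 7.1]{Ri} in general.

Let $X$ be a simple $V^G$-module. By McRae's theorem \cite{Mc}, the induced module $V\boxtimes X$ is a direct sum of $g$-twisted $V$-modules with $g\in G$. It contains $X$, because $V^G$ is a direct summand of $V$. So $X$ is a composition factor of a simple $g$-twisted module for some $g\in G$. By Theorem \ref{main}, $h_X\geq\hmin$, and equality requires $g=1$. The value $\hmin$ is attained, by restricting a $V$-module.

Now suppose that $V$ satisfies the positivity condition, so that $\hmin=0$. If $h_X=0$, then $X$ occurs in a simple $V$-module of weight zero, that is, in $V$. Since $V_0=\C\1$, it follows that $X\cong V^G$.
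\prend

\end{document}
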